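\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,paralist,geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\F{\mathbb{F}}
\newcommand\id{\mathrm{id}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\conv{conv}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\im{im}
\title{Simple polytopes that are high-dimensional expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $d\ge4$ we construct simple $d$-polytopes with facets of bounded size that are
expanders up to dimension $k=\lfloor d/2\rfloor-1$. Every continuous map from the boundary
to $\R^k$ has a fiber that meets a constant fraction of the facets, and the Hodge Laplacians
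of the dual polytope have a uniform spectral gap in all degrees below~$k$.
In the other direction, the boundary of every simple $d$-polytope with $f$ facets has a map to
$\R^{d-2}$ whose fibers meet only $O(\sqrt f)$ facets.
\end{abstract}

\section{Introduction}

By the theorem of Lipton \& Tarjan \cite{LT}, the graph of a $3$-polytope with $n$ vertices
can be cut into two parts of comparable size by removing $O(\sqrt n)$ vertices.
Kalai \cite[Conj.~20.2.12]{Kal} conjectured that $O(n^{1-1/(d-1)})$ vertices suffice for simple
$d$-polytopes. Loiskekoski \& Ziegler refuted this with simple $4$-polytopes that need
$\Omega(n/\log^{3/2}n)$ vertices \cite{LZ1}. They improved the bound to $\Omega(n/\log n)$ and asked
whether graphs of simple polytopes can be expanders \cite{LZ2}.
Adiprasito, Lackenby, Souto \& Yashfe \cite{ALSY} settled the version without convexity:
dual graphs of triangulated spheres can be expanders.

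The underlying question is how much expansion convexity permits, and separators measure only
the first level of it. For a simple $d$-polytope $P$ and $1\le k\le d-2$, define the \emph{$k$-waist}
\[
 w_k(P)\ :=\ \min_{g}\ \max_{y\in\R^k}\ \#\{\text{facets of $P$ that meet } g^{-1}(y)\},
\]
where $g$ ranges over all continuous maps $\partial P\to\R^k$.
If the facets have bounded size, then a median level set of an optimal function gives a separator of
size $O(w_1(P))$. For an even mesh on a round sphere, a linear projection gives
$w_k=O(n^{1-k/(d-1)})$, which for $k=1$ is Kalai's bound.

At the opposite extreme are Gromov's \emph{topological expanders} \cite{Gro}: complexes for which every
map to $\R^k$ has a fiber meeting a constant fraction of the $k$-faces.
For $k\ge2$, examples of bounded degree are hard to find. For instance, products of expander graphs fail,
since they map to the plane through a drawing of one factor. The first examples were obtained from quotients of
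affine buildings by Kaufman, Kazhdan \& Lubotzky \cite{KKL} for $k=2$, and by
Evra \& Kaufman \cite{EK} for all~$k$. Bader \& Sauer \cite{BS} proved a linear
$2$-waist inequality for the finite covers of a manifold with Kazhdan fundamental group.
All these spaces have large fundamental groups. We show that the same behavior occurs on the
boundary of a convex polytope.

\begin{theorem}\label{thm:main}
Let $d\ge4$ and $k=\lfloor d/2\rfloor-1$. There are a constant $C=C(d)$ and simple
$d$-polytopes $P$ with an arbitrarily large number $n$ of vertices, and with at most $C$ vertices in each facet,
that have the following properties. Here $K$ is the boundary complex of the simplicial polytope dual to~$P$.
\begin{compactenum}[\rm(a)]
\item Every continuous map $\partial P\to\R^k$ has a fiber that meets at least $n/C$ facets.
 Thus $w_1(P),\dots,w_k(P)$ are all of order~$n$.
\item For $0\le i<k$, all nonzero eigenvalues of the Hodge Laplacian on $C^i(K;\R)$ are at least~$1/C$.
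\item For $0\le i<k$, every cochain $\alpha\in C^i(K;\Q)$ differs from a coboundary
 (a constant, if $i=0$) on at most $C\,|\supp\delta\alpha|$ faces.
\end{compactenum}
\end{theorem}

Degree $0$ of the theorem answers the question from \cite{LZ2}; see Corollary~\ref{cor:graph}.
For $k\ge2$ we know of no earlier examples, even among non-polytopal spheres.

Convexity does impose a limit. The planar separator theorem extends to all dimensions as a statement
about sweeping the boundary by curves.

\begin{theorem}\label{thm:upper}
For fixed $d\ge3$, every simple $d$-polytope with $f$ facets satisfies $w_{d-2}(P)=O(\sqrt f)$.
\end{theorem}

The range $\lfloor d/2\rfloor\le k\le d-3$ remains open.

The main step for Theorem~\ref{thm:main} is an embedding theorem. Every tower of coverings of
$k$-complexes, with boundedly many sheets at each step, fits into a simplicial $(2k+2)$-polytope
of bounded degree and linear size. The idea of making room for an expander by means of a telescope of smaller
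complexes is taken from \cite{ALSY}. We realize it in convex position by splitting points on the moment curve,
and by surrounding them with ``shields'' that keep the degrees bounded. The expanders that we feed into
this construction are the known ones.

Section~\ref{sec:construct} proves the embedding theorem. Section~\ref{sec:no} shows that the
polytope inherits the expansion of the tower, which yields Theorem~\ref{thm:main}.
Theorem~\ref{thm:upper} is proved in Section~\ref{sec:small}, and Section~\ref{sec:more} discusses extensions and limits.

\section{Shielded towers on the moment curve}\label{sec:construct}

All complexes are finite and simplicial. The degree of a vertex is the number of its neighbors.
A \emph{tower} of dimension $k$ and bound $D$ is a sequence of simplicial maps
\[
 X_0\xleftarrow{\ \pi\ }X_1\xleftarrow{\ \pi\ }\cdots\xleftarrow{\ \pi\ }X_m
\]
between nonempty complexes of dimension at most $k$ with degrees at most $D$, such that $\pi$ is
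injective on each face, and every vertex of $X_j$, $j<m$, has between $1$ and $D$ preimages.
We write $n_j$ for the number of vertices of~$X_j$.

\begin{theorem}\label{thm:embed}
Let $d\ge2k+2$. For every tower of dimension $k$ and bound $D$ there is a simplicial $d$-polytope with at most
$C(n_0+\dots+n_m)$ vertices, all of degree at most $C$, whose boundary complex contains
$X_m$ as an induced subcomplex. The constant $C$ depends only on $d$, $D$ and~$n_0$.
\end{theorem}

Let $\gamma(t)=(t,t^2,\dots,t^d)$ be the moment curve. To \emph{place} a complex $X$ of dimension at most $k$
is to choose distinct points $x_v=\gamma(t_v)$ for its vertices.
Since $d\ge 2k+2$, each nonempty face $\sigma\in X$ then determines an affine function $h_\sigma$ on $\R^d$ by
\[
 h_\sigma(\gamma(t))=\prod_{v\in\sigma}(t-t_v)^2 .
\]
These are the functions from the classical proof that cyclic polytopes are neighborly.
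They depend continuously on the parameters $t_v$. We call a point \emph{admissible} if all $h_\sigma$ are
strictly positive at it. A set is in \emph{general position} if any $d+1$ of its points are affinely
independent. The convex hull of such a set is simplicial.

\begin{lemma}[Shields]\label{lem:shield}
There is a number $s=s(d,D)$ with the following property. Let $X$ be a placed complex with degrees at most $D$.
Let $B$ be a finite set of at least $d+1$ admissible points that, together with the $x_v$, is in general position.
Then there are sets $A_v$ of at most $s$ admissible points, arbitrarily close to $x_v$, such that
$S=B\cup\bigcup_v(\{x_v\}\cup A_v)$ is in general position, and in the boundary complex of $\conv S$
\begin{compactenum}[\rm(i)]
\item the subcomplex induced on the points $x_v$ is $X$;
\item each neighbor of $x_v$ lies in $\{x_u\}\cup A_u$, where $u=v$ or $u$ is adjacent to $v$ in~$X$.
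\end{compactenum}
\end{lemma}

\begin{proof}
For each vertex $v$ consider the cone
\[
 O_v=\{y\in\R^d: h_\sigma(x_v+y)\ge0\text{ for all }\sigma\in X\text{ with }v\in\sigma\}.
\]
It is given by at most $2^D$ homogeneous inequalities, so it is generated by at most $s=s(d,D)$ vectors.
Let $Y_v$ be the finite set that consists of
\begin{compactitem}
\item the points of $B$,
\item the points $x_u$, where $u\ne v$ is not adjacent to $v$, and
\item the barycenters of the vertex sets $\rho\ni v$ that are not faces of $X$.
\end{compactitem}
Every $h_\sigma$ with $v\in\sigma$ is strictly positive on $Y_v$; for the barycenters this holds because
$\rho\not\subseteq\sigma$. Hence $Y_v-x_v$ lies in the interior of~$O_v$.

Lying in the interior of the cone spanned by finitely many vectors is an open condition on those vectors.
So we can move the generators of $O_v$ slightly into its interior, to vectors $r_1,\dots,r_s$,
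such that $Y_v$ lies in the interior of $N_v:=x_v+\operatorname{cone}(r_1,\dots,r_s)$.
Put $A_v=\{x_v+\eta r_1,\dots,x_v+\eta r_s\}$ with $\eta>0$ small.

The points of $A_v$ are admissible. For $\sigma\ni v$ this holds because the $r_i$ are interior to $O_v$,
and for $\sigma\not\ni v$ because $h_\sigma(x_v)>0$. For small $\eta$, the interior of $N_v$ also contains
$A_u$ for every $u\neq v$ that is not adjacent to~$v$. All these conditions are open, so a small
perturbation of the sets $A_v$ achieves general position.

Each $\sigma\in X$ is a face of $\conv S$, since $h_\sigma$ is nonnegative on $S$ and vanishes exactly on~$\sigma$.
A supporting hyperplane of $\conv S$ through $x_v$ also supports $N_v$, so it misses the interior of $N_v$.
This excludes the non-faces $\rho$ in (i) and all the unwanted neighbors in~(ii).
\end{proof}

\begin{lemma}[Clusters]\label{lem:cluster}
Let $S\subset\R^d$ be a finite set of at least $d+1$ points in general position, and let $W\subseteq S$.
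There is an $\eps>0$ with the following property. Let $S'$ be a set in general position that arises from $S$
by replacing each $w\in W$ by a nonempty finite set of points within distance $\eps$ of $w$,
and let $\phi:S'\to S$ collapse these clusters. Then the boundary complexes $K$ of $\conv S$ and $K'$ of $\conv S'$
satisfy:
\begin{compactenum}[\rm(i)]
\item $\phi$ is a simplicial map $K'\to K$;
\item $K$ and $K'$ have the same faces on the vertex set $S\setminus W$;
\item for each nonempty $\tau\in K$, the subcomplex $\phi^{-1}(\tau)$ of $K'$ is contractible.
\end{compactenum}
\end{lemma}

\begin{proof}
If $\rho\subseteq S$ is not a face of $K$, then by general position its barycenter is an interior point of $\conv S$.
For small $\eps$, the barycenter of any choice of one preimage for each point of $\rho$ is then interior to $\conv S'$.
So no face of $K'$ maps onto $\rho$, which proves (i).

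For a nonempty $\tau\in K$, take an affine function that vanishes on $\tau$ and is positive on $S\setminus\tau$.
If $\tau\cap W=\emptyset$, it shows that $\tau\in K'$. With (i), this proves (ii).
In general, subtracting a small constant gives a function $h$ that is negative on the points of $S'$ over $\tau$
and positive on all others. So $\phi^{-1}(\tau)$ is the subcomplex induced on the vertices with $h<0$.
It is a deformation retract of $\partial(\conv S')\cap\{h<0\}$, which is an open ball.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
We construct sets $S_0,\dots,S_m$ in general position. Each $S_j$ consists of a placement of $X_j$,
whose points we call \emph{active}, and a set $B_j$ of admissible points.
For $S_0$, place $X_0$, take $d+1$ further points on the moment curve as $B$, and apply Lemma~\ref{lem:shield}.

Given $S_j$, take $\eps$ from Lemma~\ref{lem:cluster}, with $W$ the set of active points.
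Delete the active points, and place $X_{j+1}$ with each $t_u$ very close to $t_{\pi(u)}$.
Since $\pi$ is injective on faces, $h_\sigma$ is then close to $h_{\pi(\sigma)}$ for every $\sigma\in X_{j+1}$.
Hence the points of $B_j$ stay admissible. We can keep general position, because a hyperplane meets the moment
curve in finitely many points. Now apply Lemma~\ref{lem:shield} with $B=B_j$ to obtain $S_{j+1}$.
We choose all points so close that the cluster
$\bigcup_{\pi(u)=v}(\{x_u\}\cup A_u)$ lies within distance $\eps$ of~$x_v$.

Let $K_j$ be the boundary complex of $\conv S_j$. The points of $S_0$ have \emph{level} $0$, and the points
created in the passage to $S_j$ have level~$j$. A face of $K_j$ is \emph{active} if it has an active vertex.
The other faces form a subcomplex $L_j$. The two lemmas give:
\begin{compactitem}
\item[(P1)] The subcomplex of $K_j$ induced on the active vertices is $X_j$.
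 All vertices of an active face of $K_j$ have level~$j$.
\item[(P2)] The simplicial map $\phi:K_{j+1}\to K_j$ sends the vertices of level $j+1$ to active vertices and fixes all others.
 The preimage of each nonempty face is contractible.
 The subcomplex of $K_{j+1}$ induced on the levels $\le j$ is $L_j$.
\end{compactitem}
In particular $L_0\subseteq L_1\subseteq\dots\subseteq L_m\subseteq K_m$.

It remains to bound the degrees. Put $M=(D+1)(s+1)$. Each cluster has at most $M$ points, and each active vertex
has fewer than $M$ neighbors. So a vertex of level $j\ge1$ has degree at most $M^2$ in $K_j$,
while the size of $K_0$ is bounded in terms of $d,D,n_0$.
In the passage to $K_{j+1}$, the degree of an inactive vertex of level $j$ grows by a factor of at most~$M$.
After that the vertex has no active neighbor, by (P1), so its neighbors never change again.
Thus all $K_j$ have uniformly bounded degrees. Finally, $|S_m|\le d+1+(s+1)\sum_j n_j$.
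\end{proof}

\section{No small separators}\label{sec:no}

Let $\F$ be a field with an absolute value. For a cochain with values in $\F$ put
$\|\alpha\|^2=\sum_\sigma|\alpha(\sigma)|^2$. We use augmented complexes, so the coboundaries in degree $0$ are
the constants. A complex $X$ is \emph{$c$-expanding in degree $i$} if for every $\alpha\in C^i(X;\F)$ there is a
$\beta\in C^{i-1}(X;\F)$ with
\[
 \|\alpha-\delta\beta\|\ \le\ c\,\|\delta\alpha\| .
\]
Over $\R$, expansion in the degrees $0,\dots,k-1$ gives the spectral gap of Theorem~\ref{thm:main}(b).
Over $\Q$ we use the trivial absolute value. Then $\|\alpha\|^2=|\supp\alpha|$, and expansion is
the property in Theorem~\ref{thm:main}(c).

\subsection{An expanding tower}

The next statement is assembled from known results.

\begin{proposition}\label{prop:tower}
For each $k\ge1$ there are $c,\mu>0$, a prime $\ell$, and an infinite sequence of $\ell$-fold coverings
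$X_0\leftarrow X_1\leftarrow\cdots$ of pure $k$-dimensional complexes such that for all $j$:
\begin{compactenum}[\rm(i)]
\item $X_j$ is $c$-expanding in the degrees $0,\dots,k-1$, both over $\R$ and over $\Q$;
\item for every continuous map $X_j\to\R^k$, some point lies in the images of at least $\mu n_j$ of the $k$-faces.
\end{compactenum}
\end{proposition}

\begin{proof}
Let $r=k+2$, let $q$ be a large prime, and let $\mathcal B$ be the $r$-dimensional Bruhat--Tits building of
$\mathrm{PGL}_{r+1}(\Q_q)$. This group has a cocompact lattice \cite{BH}.
The lattice is a finitely generated linear group, so it has a finite index subgroup $\Gamma_0$ that is
residually a finite $\ell$-group for some prime $\ell$ \cite[Ch.~4]{Weh}.
After passing to a further subgroup of finite index, $\Gamma_0$ preserves types, and each of its nontrivial
elements moves every vertex by a distance of at least~$4$.
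An infinite residually finite $\ell$-group has a subgroup of index $\ell$, so there is a chain
$\Gamma_0>\Gamma_1>\cdots$ with all indices equal to~$\ell$.
The quotients $Y_j=\Gamma_j\backslash\mathcal B$ are simplicial complexes with the same links as $\mathcal B$.
Let $X_j$ be the $k$-skeleton of~$Y_j$.

We use four facts. The degrees are bounded, so it does not matter whether faces are weighted, as in the
references, or simply counted. No constant depends on~$j$.
\begin{compactenum}[(1)]
\item The $1$-dimensional links are complete bipartite graphs or incidence graphs of projective planes of order $q$.
 By Oppenheim's descent theorem \cite{Opp}, the random walks on the graphs of $Y_j$ and of all its links of positive dimension
 therefore have second eigenvalue at most $\lambda$, where $\lambda\to0$ as $q\to\infty$.
 For small $\lambda$, Garland's method \cite{Gar,Opp} shows that $Y_j$ is uniformly expanding over $\R$ in all degrees
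 $i<r$. In particular $\widetilde H^i(Y_j;\Q)=0$ for $i<r$.
\item The links of nonempty faces are spherical buildings. These are coboundary expanders, with a constant that
 depends only on $r$. See \cite{Gro,LMM} for $\F_2$, and \cite{KM,DD} for all abelian coefficient groups.
\item The local-to-global theorem (\cite{EK} for $\F_2$, and \cite{KM,DD} for all abelian groups)
 applies to any $r$-dimensional complex of bounded degree whose links are coboundary expanders as in (2),
 and whose $\lambda$ is small enough in terms of $r$ and the constant in (2).
 It states that, for $i\le r-2$, every $i$-cochain $\alpha$ differs from a cocycle on $O(|\supp\delta\alpha|)$ faces,
 and every $i$-cocycle that is not a coboundary is nonzero on a constant fraction of the $i$-faces.
\item Gromov's overlap theorem \cite{Gro}, in the form of \cite{DKW}, states that a family of $k$-complexes of
 bounded degree that satisfies the conclusions of (3) over $\F_2$ in the degrees $i<k$ has property (ii).
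\end{compactenum}
Part (i) follows from (1) over $\R$, and from (1) and (3) over $\Q$. Part (ii) follows from (3) and (4).
\end{proof}

\subsection{The polytope inherits expansion}

Most faces of $K_m$ belong to shields, so expansion of $X_m$ does not pass to $K_m$ for free.

\begin{theorem}\label{thm:transfer}
In Theorem~\ref{thm:embed}, assume that $n_{j+1}\ge2n_j$ for all $j$, and that every $X_j$ is $c$-expanding over $\F$
in the degrees $0,\dots,k-1$. Then $K_m$ is $C$-expanding over $\F$ in these degrees, where $C$ depends only on $c,d,D,n_0$.
\end{theorem}

From now on $C$ denotes various constants of this kind. A linear map between integral chain groups is \emph{bounded}
if the absolute values of the entries in each row and each column of its matrix sum to at most~$C$.
Examples are $\partial$ and $\phi$. By the Cauchy--Schwarz inequality, the transpose of a bounded map increases the norm of a
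cochain by a factor of at most~$C$.

The following lemma pushes chains of dimension at most $k$ off the active part.

\begin{lemma}\label{lem:push}
For $j<m$ and $i\le k$ there are bounded maps $\psi_j:C_i(K_j)\to C_i(L_j)$ and $H_j:C_i(K_{j+1})\to C_{i+1}(K_{j+1})$ such that:
\begin{compactenum}[\rm(i)]
\item $\psi_j$ commutes with $\partial$, is the identity on $L_j$, and maps active faces to chains whose vertices have level $j$;
\item $\id-\psi_j\phi=\partial H_j+H_j\partial$, the map $H_j$ vanishes on $L_j$, and its values involve only vertices
 of levels $j$ and $j+1$.
\end{compactenum}
The map $\psi_j$ is defined in the same way for all $j<m$; for $j=m$ we put $\psi_m=\id$.
\end{lemma}

\begin{proof}
For a nonempty face $\sigma\in X_j$ with $|\sigma|$ vertices, the link of $\sigma$ in $K_j$ is a sphere of dimension $d-1-|\sigma|$.
By (P1) its active vertices induce the link of $\sigma$ in $X_j$, which has dimension at most $k-|\sigma|$.
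Let $W_\sigma$ be the subcomplex of the link induced on the remaining vertices.
By Alexander duality, $\widetilde H_l(W_\sigma;\mathbb Z)=0$ whenever $d-2-|\sigma|-l>k-|\sigma|$.
Since $d\ge2k+2$, this covers all $-1\le l\le k-1$.
Hence there are maps $\kappa_\sigma:C_l(W_\sigma)\to C_{l+1}(W_\sigma)$ with
$\partial\kappa_\sigma+\kappa_\sigma\partial=\id$ for $l\le k-1$.
The complexes $W_\sigma$ have bounded size, so these maps can be chosen with bounded coefficients.

Every active face is uniquely a join $\sigma*\tau$, with $\emptyset\ne\sigma\in X_j$ and $\tau\in W_\sigma$ possibly empty.
If its dimension is at most $k$, then $\dim\tau\le k-1$. Define
\[
 \kappa(\sigma*\tau)=(-1)^{|\sigma|}\,\sigma*\kappa_\sigma(\tau),\qquad \kappa=0\ \text{ on }L_j,\qquad
 T=\id-\partial\kappa-\kappa\partial .
\]
The map $T$ commutes with $\partial$ and is the identity on $L_j$.
From $\partial(\sigma*\tau)=\partial\sigma*\tau+(-1)^{|\sigma|}\sigma*\partial\tau$ we see that the terms of
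$T(\sigma*\tau)$ that contain all of $\sigma$ cancel. So $T$ lowers the number of active vertices,
and $\psi_j:=T^{k+1}$ takes values in $L_j$. It maps active faces to sums of faces of active faces,
which have level $j$ by (P1). This proves (i). Moreover,
\[
 \id-\psi_j=\partial G+G\partial,\qquad\text{where } G=\kappa\,(\id+T+\dots+T^k).
\]
The bounded map $G$ vanishes on $L_j$, and its values are sums of active faces.

By (P2) and the acyclic carrier lemma, there is an augmentation preserving chain map $\iota:C(K_j)\to C(K_{j+1})$
carried by $\tau\mapsto\phi^{-1}(\tau)$. There is also a homotopy $H'$ with $\id-\iota\phi=\partial H'+H'\partial$,
carried by $\tau\mapsto\phi^{-1}(\phi(\tau))$. The carriers have bounded size, so both maps can be chosen bounded.
On a face of $L_j$ the carrier is that face itself, so $\iota=\id$ and $H'=0$ on~$L_j$.
In particular $\iota\psi_j=\psi_j$, and $H_j:=H'+\iota G\phi$ satisfies the identity in (ii).
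It vanishes on $L_j$. Its values lie over active faces of $K_j$, so they involve only the levels $j$ and $j+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Let $\alpha\in C^i(K_m)$ with $0\le i<k$, and put $\omega=\delta\alpha$.
Let $E_j$ be the norm of the restriction of $\omega$ to the faces whose vertices all have level $j$ or $j+1$.
Then $\sum_jE_j^2\le2\|\omega\|^2$.

Define $\alpha_j=\alpha\circ\psi_j\in C^i(K_j)$, so that $\alpha_m=\alpha$ and $\delta\alpha_j=\omega\circ\psi_j$.
Lemma~\ref{lem:push}(i) gives
\begin{equation}\label{eq:one}
 \|\delta\alpha_j|_{X_j}\|\le CE_j,\qquad \|\delta\alpha_0\|\le CE_0 .
\end{equation}
Now apply $\alpha\circ\psi_{j+1}$ to the identity in Lemma~\ref{lem:push}(ii). Since $\psi_{j+1}\psi_j=\psi_j$, we get
\begin{equation}\label{eq:two}
 \alpha_{j+1}=\phi^*\alpha_j+\eta_j+\delta(\alpha\psi_{j+1}H_j),\qquad \eta_j:=\omega\psi_{j+1}H_j .
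\end{equation}
Here $\eta_j$ vanishes on $L_j$, and $\|\eta_j\|\le CE_j$. For $i=0$ the last term in \eqref{eq:two} is zero.
Finally, $K_0$ is a $(d-1)$-sphere of bounded size. It has a bounded integral chain contraction in the degrees below $d-1$,
so it is $C$-expanding in degree~$i$.

\smallskip\noindent\emph{The case $i\ge1$.}
We choose representatives $\rho_j\in\alpha_j+\im\delta$ one level at a time. Each is a correction of a
preliminary representative $\rho_j'$. By \eqref{eq:one} we can start with $\|\rho'_0\|\le CE_0$.

Suppose that $\rho'_j$ is given. By \eqref{eq:one} and the expansion of $X_j$ in degree $i$,
\[
 \rho'_j|_{X_j}=\delta\beta+\zeta\qquad\text{with }\|\zeta\|\le CE_j .
\]
By expansion in degree $i-1$ we may assume that $\|\beta\|\le c\|\delta\beta\|\le c(\|\rho_j'|_{X_j}\|+\|\zeta\|)$.
Extend $\beta$ by zero to $K_j$, and put $\rho_j=\rho'_j-\delta\beta$. Then
\begin{equation}\label{eq:three}
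 \|\rho_j|_{X_j}\|\le CE_j,\qquad \rho_j=\rho'_j\ \text{ on }L_j,\qquad
 \|\rho_j-\rho'_j\|\le C\big(\|\rho'_j|_{X_j}\|+E_j\big).
\end{equation}
If $j<m$, continue with $\rho'_{j+1}:=\phi^*\rho_j+\eta_j$. By \eqref{eq:two} it lies in $\alpha_{j+1}+\im\delta$.

Errors do not accumulate in this process, because $\phi$ maps every active face of $K_{j+1}$ into $X_j$, by (P1) and (P2).
Indeed, the first bound in \eqref{eq:three} then shows that $\rho'_{j+1}$ has norm at most $CE_j$ on the active faces.
So the norm $a_j$ of $\rho_j$ on the active faces of $K_j$ satisfies
\[
 a_0\le CE_0,\qquad a_{j+1}\le C(E_j+E_{j+1}).
\]
The faces of $L_{j+1}\setminus L_j$ map to active faces of $K_j$, so $\rho_{j+1}$ has norm at most $C(a_j+E_j)$ on them.
On $L_j$ we have $\rho_{j+1}=\rho_j$. Summing over the levels gives
\[
 \|\rho_m\|^2\ \le\ \|\rho_0\|^2+C\sum_{j<m}(a_j+E_j)^2+a_m^2\ \le\ C\sum_jE_j^2\ \le\ C\|\omega\|^2 .
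\]
Since $\rho_m\in\alpha+\im\delta$, this is the claim.

\smallskip\noindent\emph{The case $i=0$.}
By \eqref{eq:one} there are constants $b_j\in\F$ with $\|(\alpha_j-b_j)|_{X_j}\|\le CE_j$.
For $j=0$ we can choose $b_0$ so that this holds on all of $K_0$.
By \eqref{eq:two}, the function $\alpha_{j+1}-b_j$ has norm at most $CE_j$ on the vertices of level $j+1$ of $K_{j+1}$.
This has two consequences. First, $\alpha-b_j$ has norm at most $CE_j$ on the vertices of level $j+1$ of $K_m$.
Second, restricting to $X_{j+1}$ gives $\sqrt{n_{j}}\,|b_{j+1}-b_j|\le C(E_j+E_{j+1})$.
As the $n_j$ at least double in each step,
\[
 \sqrt{n_j}\,|b_j-b_m|\ \le\ C\sum_{l\ge j}2^{-(l-j)/2}E_l .
\]
By the Cauchy--Schwarz inequality, the squares of the right-hand sides sum to at most $C\sum_lE_l^2$.
Level $j+1$ has at most $Cn_j$ vertices, and level $0$ has at most $C$. Hence $\|\alpha-b_m\|^2\le C\|\omega\|^2$.
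\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:embed} to the first $m+1$ complexes from Proposition~\ref{prop:tower}.
Let $K=K_m$, and let $P$ be the dual simple polytope. All constants now depend only on~$d$.
Since $K$ has bounded degrees, the facets of $P$ have bounded size.
Since $n_j=\ell^jn_0$, the number $n$ of vertices of $P$ is of order~$n_m$.
Parts (b) and (c) follow from Theorem~\ref{thm:transfer}.

For (a), identify $\partial P$ with $K$ through their common barycentric subdivision.
Then each face $\sigma$ of $K$ is covered by the facets of $P$ that are dual to the vertices of~$\sigma$.
For any continuous $g:\partial P\to\R^k$, Proposition~\ref{prop:tower}(ii) gives a fiber that meets at least $\mu n_m$
of the $k$-faces of $X_m\subseteq K$. Each vertex lies in boundedly many of these faces, so the fiber meets
$\Omega(n)$ facets of~$P$. Maps to $\R^{k'}$ with $k'<k$ are a special case.
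\end{proof}

\begin{corollary}\label{cor:graph}
The graphs of the polytopes in Theorem~\ref{thm:main} form a family of $d$-regular expanders.
\end{corollary}

\begin{proof}
Let $U$ be a set of vertices of $P$ with $e$ outgoing edges. At most $(d-1)e$ facets are \emph{mixed}, that is,
have vertices both in $U$ and outside~$U$. Let $\alpha\in C^0(K;\Q)$ be $1$ on the facets with all vertices in $U$,
and $0$ on all others. If two adjacent facets have different values, then one of them is mixed.
So $|\supp\delta\alpha|=O(e)$, and by (c) the function $\alpha$ is constant outside $O(e)$ facets.
Hence $U$ or its complement is covered by $O(e)$ facets, and has size $O(e)$.
\end{proof}

\section{Small separators}\label{sec:small}

To prove Theorem~\ref{thm:upper} we slice $P$ into polytopes of dimension at most $3$, sweep each slice by short curves,
and patch the sweeps together. Liokumovich \& Zhou \cite{LiZh} use a similar two-step sweep for Riemannian $3$-manifolds.

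We need the planar separator theorem in its iterated form, as a bound on pathwidth \cite{Bod}.
The vertices of a planar graph of order $N$ can be assigned closed intervals in $[0,1]$ such that adjacent vertices get
intersecting intervals, and each point lies in $O(\sqrt N)$ of the intervals.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $p:\R^d\to\R^{d-3}$ be a coordinate projection. Fix $y\in p(P)$, and consider the slice $S=P\cap p^{-1}(y)$.
It has dimension at most $3$, and at most $6f$ nonempty proper faces.
The comparability graph of these faces is planar. Assign intervals $J_G$ to them as above.

Let $F$ be a facet of $P$ that meets $S$. If $F\supseteq S$, put $I_F=[0,1]$.
Otherwise let $I_F$ be the union of the $J_G$ over all nonempty faces $G\subseteq F\cap S$.
This is an interval, since each such $J_G$ meets $J_{F\cap S}$.
As $P$ is simple, each point lies in at most $d$ facets. So each $t\in[0,1]$ lies in at most $w=O(\sqrt f)$ of the intervals $I_F$.
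If a proper face $E$ of $P$ meets $S$, then it contains a vertex of $S$.
Hence the intervals $I_F$ with $F\supseteq E$ have a common point $t_E$.

Let $U_y$ be an open neighborhood of $y$ that misses the projections of all faces of $P$ disjoint from $S$.
For $x\in\partial P\cap p^{-1}(U_y)$ put
\[
 g_y(x)=\sum_E\lambda_E(x)\,t_E\Big/\sum_E\lambda_E(x).
\]
Here $E$ ranges over the proper faces that meet $S$, and $\lambda_E(x)$ is the distance from $x$ to the union of the
facets that do not contain~$E$. The denominator is positive, as is seen by taking for $E$ the smallest face that contains~$x$.
If $x$ lies in a facet $F$ and $\lambda_E(x)>0$, then $F\supseteq E$. Hence $g_y(x)\in I_F$.
So $g_y$ is continuous, takes values in $[0,1]$, and each of its level sets meets at most $w$ facets.

The barycentric coordinates of a fine triangulation of $p(P)$ give a finite partition of unity $(\chi_l)$ with
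$\supp\chi_l\subseteq U_{y_l}$ for suitable points $y_l$, such that at most $d-2$ of the $\chi_l$ are nonzero at any point.
Define
\[
 g(x)=\max\big\{\,g_{y_l}(x)+d\,\chi_l(p(x))\ :\ p(x)\in U_{y_l}\big\}.
\]
Some $\chi_l(p(x))$ is at least $1/(d-2)$, so $g(x)>1$. The terms with $\chi_l(p(x))=0$ are at most $1$,
so they never attain the maximum. It follows that $g$ is continuous on $\partial P$.
The fiber of $(p,g):\partial P\to\R^{d-2}$ over $(y,t)$ is contained in the union of the level sets
$\{g_{y_l}=t-d\chi_l(y)\}$ with $\chi_l(y)>0$. Thus it meets at most $(d-2)w$ facets.
\end{proof}

\section{More generally}\label{sec:more}

Theorem~\ref{thm:embed} uses no expansion, and the maps in the tower need not be coverings.
Its dimension bound is optimal, since by the van Kampen--Flores theorem the $k$-skeleton of the $(2k+2)$-simplex
does not embed into the boundary of a polytope of dimension less than $2k+2$.

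Theorem~\ref{thm:transfer} holds over every field. We applied it in characteristic zero, where Garland's theorem
makes the cohomology of the tower vanish. Coboundary expanders over $\F_2$ of bounded degree have recently been announced in
every dimension \cite{OAI}. Any such family that forms a tower with $n_{j+1}\ge2n_j$ would give Theorem~\ref{thm:main}(c)
over $\F_2$. We do not claim this here.

For simple $d$-polytopes with $n$ vertices and facets of bounded size, we now know that $w_k$ can be of order $n$ if
$k\le d/2-1$, and that it is always $O(\sqrt n)$ if $k=d-2$. For $d=4$ this decides in all cases whether a linear waist is
possible. The first open case is $d=5$, $k=2$: does the boundary of every simple $5$-polytope with facets of
bounded size have a map to the plane whose fibers meet $o(n)$ facets?

\begin{small}
\begin{thebibliography}{99}
\bibitem{ALSY} K.~Adiprasito, M.~Lackenby, J.~Souto and G.~Yashfe, \emph{On graphs, homology bases, and triangulated homology spheres}, arXiv:2509.06275.
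\bibitem{BS} U.~Bader and R.~Sauer, \emph{Uniform waist inequalities in codimension two for manifolds with Kazhdan fundamental group}, preprint, 2024.
\bibitem{Bod} H.~L. Bodlaender, \emph{A partial $k$-arboretum of graphs with bounded treewidth}, Theoret. Comput. Sci. 209 (1998), 1--45.
\bibitem{BH} A.~Borel and G.~Harder, \emph{Existence of discrete cocompact subgroups of reductive groups over local fields}, J. Reine Angew. Math. 298 (1978), 53--64.
\bibitem{DD} Y.~Dikstein and I.~Dinur, \emph{Coboundary and cosystolic expansion without dependence on dimension or degree}, arXiv:2304.01608.
\bibitem{DKW} D.~Dotterrer, T.~Kaufman and U.~Wagner, \emph{On expansion and topological overlap}, Geom. Dedicata 195 (2018), 307--317.
\bibitem{EK} S.~Evra and T.~Kaufman, \emph{Bounded degree cosystolic expanders of every dimension}, J. Amer. Math. Soc. 37 (2024), 39--68.
\bibitem{Gar} H.~Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. 97 (1973), 375--423.
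\bibitem{Gro} M.~Gromov, \emph{Singularities, expanders and topology of maps. Part 2}, Geom. Funct. Anal. 20 (2010), 416--526.
\bibitem{Kal} G.~Kalai, \emph{Polytope skeletons and paths}, in: Handbook of Discrete and Computational Geometry, 2nd ed., CRC Press, 2004, 455--476.
\bibitem{KKL} T.~Kaufman, D.~Kazhdan and A.~Lubotzky, \emph{Isoperimetric inequalities for Ramanujan complexes and topological expanders}, Geom. Funct. Anal. 26 (2016), 250--287.
\bibitem{KM} T.~Kaufman and D.~Mass, \emph{Good distance lattices from high dimensional expanders}, arXiv:1803.02849.
\bibitem{LiZh} Y.~Liokumovich and X.~Zhou, \emph{Sweeping out $3$-manifold of positive Ricci curvature by short $1$-cycles via estimates of min-max surfaces}, Int. Math. Res. Not. (2018), 1129--1152.
\bibitem{LT} R.~J. Lipton and R.~E. Tarjan, \emph{A separator theorem for planar graphs}, SIAM J. Appl. Math. 36 (1979), 177--189.
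\bibitem{LZ1} L.~Loiskekoski and G.~M. Ziegler, \emph{Simple polytopes without small separators}, arXiv:1510.00511.
\bibitem{LZ2} L.~Loiskekoski and G.~M. Ziegler, \emph{Simple polytopes without small separators, II: Thurston's bound}, arXiv:1708.06718.
\bibitem{LMM} A.~Lubotzky, R.~Meshulam and S.~Mozes, \emph{Expansion of building-like complexes}, Groups Geom. Dyn. 10 (2016), 155--175.
\bibitem{OAI} OpenAI, \emph{Bounded-degree coboundary expanders in every dimension}, preprint, September 2026, github.com/openai/math.
\bibitem{Opp} I.~Oppenheim, \emph{Local spectral expansion approach to high dimensional expanders, Part I: Descent of spectral gaps}, Discrete Comput. Geom. 59 (2018), 293--330.
\bibitem{Weh} B.~A.~F. Wehrfritz, \emph{Infinite Linear Groups}, Springer, 1973.
\end{thebibliography}
\end{small}

\end{document}
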